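\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\bq}{\mathbf q}
\newcommand{\bh}{\mathbf h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sums of four squares of primes]
{On the number of representations as a sum of\\ four squares of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11P32, 11N36, 11B30.}
\keywords{Waring--Goldbach problem, Gowers norms, sieve method.}

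\begin{abstract}
Let $R(n)$ be the number of ways to write $n$ as a sum of four squares of primes. We prove that $R(n)\ge n(\log n)^{-5.173}$ for every large $n\equiv4\pmod{24}$; the conjectured exponent is $4$. This sharpens a recent theorem of Green and Peluse, where the exponent is an unspecified constant. We also show that almost every prime $p<n^{1/2}$ with $p^2\not\equiv n\pmod 5$ occurs in a representation of $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R(n)$ denote the number of solutions in primes of
\begin{equation}\label{eq}
p_1^2+p_2^2+p_3^2+p_4^2=n,
\end{equation}
and let $\mathcal A$ be the set of positive integers $n\equiv4\pmod{24}$. The circle method predicts that $R(n)$ has the order $\mathfrak S(n)n(\log n)^{-4}$ for $n\in\mathcal A$, where the singular series satisfies $1\ll\mathfrak S(n)\ll\log\log n$.

For a long time, progress was measured by the number $E(N)$ of $n\in\mathcal A\cap[1,N]$ with $R(n)=0$. Hua \cite{Hua} saved a power of $\log N$ over the trivial bound, and Liu and Liu \cite{LL} saved a power of $N$. After work of Wooley \cite{Wool} and others, the exponent was lowered to $3/8+\eps$ by Liu, Wooley and Yu \cite{LWY} and to $7/20+\eps$ by Harman and Kumchev \cite{HK}. Kumchev and Zhao \cite{KZ} then obtained
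\[
E(N)\ll N^{11/32}.
\]
Very recently, Green and Peluse \cite{GP} showed that $E(N)\ll1$. They attribute the proof to an AI system, and they report that a related proof was found at the same time by Ding, Li, Liu, Sun and Zhao. In \cite[\S4]{GP} the result is made quantitative: for all large $n\in\mathcal A$,
\begin{equation}\label{GP}
R(n)\gg n(\log n)^{-C}
\end{equation}
with an unspecified absolute constant $C$. Our main result brings the exponent to within $1.18$ of the conjectured value. It involves the constant of the multiplication table problem,
\[
\delta=1-\frac{1+\log\log2}{\log2}=0.08607\ldots.
\]

\begin{theorem}\label{thm1}
Let $\eps>0$. For all sufficiently large $n\in\mathcal A$, one has
\[
R(n)\ge n(\log n)^{-5-2\delta-\eps}.
\]
\end{theorem}

We start from the central idea of \cite{GP}, which also appears in Sun's work \cite{Sun} on two primes and two almost primes. If $m$ is a sum of two squares with $k$ distinct prime factors $p\equiv1\pmod4$, then the circle $x^2+y^2=m$ carries at least $2^k$ lattice points, and one can average over them. In \cite{GP} this is done for both $p_1^2+p_2^2$ and $p_3^2+p_4^2$, with $2^k$ a large power of $\log n$.

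We make three changes. First, we use high moments of the average in place of its mean square. This allows $2^k$ to be as small as $(\log n)^{2+\eps}$. Second, we let the $k$ primes range up to $\exp((\log n)^{1-\eps})$. The known bounds for the Gowers norms of the primes cannot absorb a power of such a modulus, so we average over the $k$ primes and use a concatenation argument. Third, we impose the condition on $p_1^2+p_2^2$ only. The other two variables are treated by the half-dimensional sieve and switching, following Greaves \cite{Gre} and Sun \cite{Sun}.

We do not reach the conjectured exponent $4$. Heuristically, a circle with far fewer than $(\log n)^2$ lattice points is unlikely to contain a pair of primes, and $5+2\delta$ is the exponent that corresponds to this threshold. Going further seems to need a different idea. The constant $\delta$ arises for a similar reason in the work of Granville, Sabuncu and Sedunova \cite{GSS} on integers of the form $a^2+p^2$.

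The method also gives information on sums of three squares of primes. Every large integer that is congruent to $3$ modulo $24$ and not divisible by $5$ should be such a sum. The bound $O(N^{17/20+\eps})$ in \cite{HK} for the number of exceptions up to $N$ says nothing about a sequence as thin as $n-p^2$. For that sequence we have the following result, which shows that one prime in \eqref{eq} can be prescribed almost at will.

\begin{theorem}\label{thm2}
There is an absolute constant $c>0$ such that, for $n\in\mathcal A$, the number of primes $p<n^{1/2}$ for which $n-p^2$ is neither a multiple of $5$ nor a sum of three squares of primes is $O\big(n^{1/2}(\log n)^{-1-c}\big)$.
\end{theorem}

\begin{notation}
The letter $p$ always denotes a prime, $\tau$ is the divisor function, $\phi$ is Euler's function, and $(a,b)=\gcd(a,b)$. From now on $\eps$ is fixed and sufficiently small, $n\in\mathcal A$ is large, and
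\[
P=\lfloor n^{1/2}\rfloor,\qquad L=\log n,\qquad \ell=\log L.
\]
Implied constants may depend on $\eps$ and on other fixed parameters. A quantity is \emph{negligible} if it is $O(L^{-A})$ for every fixed $A$. A Gaussian integer is \emph{primitive} if its real and imaginary parts are coprime. We write $\Prob$ for probability and $\E$ for expectation.
\end{notation}

\section{Outline of the proof}

Put
\[
y_0=\exp(L^{\eps}),\qquad y_1=\exp(L^{1-6\eps}),\qquad \eta=L^{-5\eps},\qquad k=\lceil(2+\eps)\ell/\log2\rceil,
\]
so that $L^{2+\eps}\le2^k\le2L^{2+\eps}$. Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ with $y_0\le p<y_1$ and $p\nmid n$. Let $\cD_0$ be the set of products of $k$ distinct primes from $\mathcal P$. Every $D\in\cD_0$ satisfies $D\le n^\eta=n^{o(1)}$. By the formulas of Mertens and Stirling,
\begin{equation}\label{Theta}
\sigma:=\sum_{p\in\mathcal P}\frac1p=\frac{1-7\eps}2\,\ell+o(1),\qquad
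\Theta:=\frac{\sigma^k}{k!}=L^{-2-2\delta+O(\eps)},
\end{equation}
with an absolute constant in the exponent. Note that $\sum_{D\in\cD_0}1/D\le\Theta$. Finally, let $\cM$ be the set of positive integers $m\le n$ that have no prime factor $p\equiv3\pmod4$ and satisfy
\[
m\equiv2\pmod{24},\qquad m\equiv\pm2\pmod5.
\]

Both theorems follow from two propositions.

\begin{proposition}\label{propA}
There is an absolute constant $c_0>0$ with the following property. For each fixed $A$ there is a set $\cD\subseteq\cD_0$, satisfying
\begin{equation}\label{Dgood}
\sum_{D\in\cD_0\setminus\cD}\frac1D\ll\Theta L^{-c_0},
\end{equation}
such that all but $O(nL^{-A})$ of the integers $m\in\cM$ with a divisor in $\cD$ are sums of two squares of primes.
\end{proposition}

\begin{proposition}\label{propB}
Let $\cD\subseteq\cD_0$ satisfy \eqref{Dgood}, and let $\cQ$ be a set of at least $PL^{-1-\eps}$ primes $a\le P$ with $a^2\not\equiv n\pmod5$. Then there are $\gg n\Theta L^{-3-3\eps}$ pairs of primes $a,x$ such that $a\in\cQ$ and $n-a^2-x^2$ is an element of $\cM$ with a divisor in $\cD$.
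\end{proposition}

The exceptional set in Proposition \ref{propA} is small enough to be removed from the count in Proposition \ref{propB} by Cauchy's inequality. We prove Proposition \ref{propA} in \S\ref{sec.two}, using the estimates of \S\ref{sec.gowers}. Proposition \ref{propB} is proved in \S\ref{sec.sieve}, and the theorems are deduced in \S\ref{sec.proof}.

We use two standard sieve estimates. Let $\mathcal S$ be a finite set, and suppose that a subset $\mathcal S_p$ is given for each $p$ in some set of primes less than $z$. For a product $d$ of distinct such primes, write
\[
\Big|\bigcap_{p\mid d}\mathcal S_p\Big|=h(d)X+r_d,
\]
where $h$ is multiplicative and $0\le h(p)<1$. Let $S$ count the elements of $\mathcal S$ that lie in no $\mathcal S_p$. Put $V=\prod_p(1-h(p))$ and $V(w_1,w_2)=\prod_{w_1\le p<w_2}(1-h(p))$.

\begin{lemma}\label{sieve}
Let $Q=z^s$ with $s\ge1$.
\begin{enumerate}
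\item[(a)] If $V(w_1,w_2)^{-1}\le K(\log w_2/\log w_1)^\kappa$ for $2\le w_1<w_2\le z$, then
\[
S=XV\big(1+O_{\kappa,K}(e^{-s})\big)+O\Big(\sum_{d\le Q}|r_d|\Big).
\]
\item[(b)] If $V(w_1,w_2)^{-1}\le(1+K/\log w_1)(\log w_2/\log w_1)^{1/2}$ in the same range, and $s\le2$, then
\[
S\ge XV\big(c_1(s-1)^{1/2}-O_K((\log Q)^{-1/6})\big)-\sum_{d\le Q}|r_d|,
\]
where $c_1>0$ is absolute.
\end{enumerate}
\end{lemma}

Part (a) is the fundamental lemma \cite[Lemma 6.3]{IK}. Part (b) is Iwaniec's half-dimensional sieve; see \cite[Theorem 11.13 and Chapter 14]{FI}.

\section{Gowers norm estimates}\label{sec.gowers}

Write $\partial_hf(x)=f(x)f(x+h)$ and $\partial_{\bh}=\partial_{h_1}\cdots\partial_{h_s}$. Let $\mathcal F$ be the class of functions $f:\Z\to[-1,1]$ that vanish outside $[-P,P]$. For a tuple $\bq=(q_1,\dots,q_s)$ of positive integers not exceeding $P$, define
\[
\Av^{\bq}_{\bh}=\frac{q_1\cdots q_s}{P^s}\sum_{\substack{|h_1|,\dots,|h_s|\le2P\\ q_i\mid h_i}},\qquad
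[f]_{\bq}=\Av^{\bq}_{\bh}\frac1P\sum_x\partial_{\bh}f(x).
\]
The average $\Av^{\bq}$ has total mass $O(1)$. For $f\in\mathcal F$ the restrictions $|h_i|\le2P$ in $[f]_{\bq}$ are redundant, the order of the $q_i$ is immaterial, and
\begin{equation}\label{nest}
0\le[f]_{\bq}\ll1,\qquad[f]_{\bq,\bq'}=\Av^{\bq}_{\bh}[\partial_{\bh}f]_{\bq'}.
\end{equation}
When $\bq$ consists of $t$ ones we write $[f]_{(t)}$. Up to a bounded factor, this is the $2^t$th power of the Gowers $U^t$ norm of $f$ on $[-P,P]$.

Let $w=\exp((\log P)^{1/10})$ and $W=\prod_{p<w}p$. We define two even functions, vanishing outside $[-P,P]$ and given inside it by
\[
\lambda(x)=1_{|x|\text{ prime}}\log|x|,\qquad\lambda^\sharp(x)=\frac W{\phi(W)}1_{(x,W)=1}.
\]
Then $\lambda^\sharp\ll L^{1/10}$, and $g=(\lambda-\lambda^\sharp)/L$ belongs to $\mathcal F$.

\begin{lemma}\label{uniform}
For each fixed $t$, the quantity $[g]_{(t)}$ is negligible.
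\end{lemma}

\begin{proof}
For all fixed $t$ and $A$, the von Mangoldt function satisfies
\[
\|\Lambda-\lambda^\sharp\|_{U^t[1,P]}\ll(\log P)^{-A}.
\]
This is due to Leng \cite{Leng} and rests on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}. It also follows from \cite[Proposition 4.6]{MTW} together with the bound in \cite[\S2]{TT} for the contribution of a possible Siegel zero. The proper prime powers are too sparse to matter, so the lemma follows from the triangle inequality.
\end{proof}

\begin{lemma}\label{box}
Let $\Omega$ be a finite subset of an abelian group, and let $H_1,\dots,H_s$ be subgroups. Suppose that $|H_i\cap(\Omega-\Omega)|\ll M_i$ and that $\Omega$ meets $O(M/M_i)$ cosets of $H_i$. If $f$ is a real function supported on $\Omega$, and each $b_i\ll1$ is a real function constant on the cosets of $H_i$, then
\[
\Big|\frac1M\sum_xf(x)b_1(x)\cdots b_s(x)\Big|^{2^s}\ll\frac1{MM_1\cdots M_s}\sum_{\bh\in H_1\times\dots\times H_s}\sum_x\partial_{\bh}f(x).
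\]
\end{lemma}

\begin{proof}
Cauchy's inequality over the cosets of $H_s$ gives
\[
\Big|\frac1M\sum_xf(x)\prod_{i\le s}b_i(x)\Big|^2\ll\frac1{M_s}\sum_{h\in H_s\cap(\Omega-\Omega)}\frac1M\sum_x\partial_hf(x)\prod_{i<s}\partial_hb_i(x).
\]
This is the case $s=1$. The general case follows by H\"older's inequality and induction.
\end{proof}

The next lemma is a concatenation theorem. Such results originate with Tao and Ziegler \cite{TZ} and, with polynomial bounds, with Peluse and Prendiville \cite{PP}. Green and Sawhney \cite{GS} used them for sums over imaginary quadratic integers. Our proof adapts an argument of Kuca \cite{Kuca}; see also \cite{KKL}.

\begin{lemma}\label{concat}
Let $\bq$ be a random $s$-tuple of positive integers not exceeding $P^{1/4}$, and let $\bq'$ be an independent copy. Suppose that for every $A$ there is a $B$ with
\begin{equation}\label{spread}
\Prob\big((q_i,q_i')>L^B\big)\ll L^{-A}\qquad(1\le i\le s).
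\end{equation}
Then there is a $t=t(s)$ such that, for every $A$, there is a $B$ with
\[
\E[f]_{\bq}\ll L^{-A}+L^B[f]_{(t)}\qquad\text{for all }f\in\mathcal F.
\]
The constants depend on the distribution of $\bq$ only through those in \eqref{spread}.
\end{lemma}

\begin{proof}
Define
\[
f^*_{\bq}(x)=\frac{q_1\cdots q_s}{P^s}\sum_{\bh:\ q_i\mid h_i}\ \prod_{\omega\in\{0,1\}^s\setminus\{0\}}f(x+\omega\cdot\bh).
\]
Then $f^*_{\bq}\ll1$ and $[f]_{\bq}=P^{-1}\sum_xf(x)f_{\bq}^*(x)$. Put $d=(q_1,q_1')$, $\mathbf r=(q_2,\dots,q_s)$ and $\mathbf r'=(q_2',\dots,q_s')$. We claim that, for every interval $I\subseteq[-P,P]$,
\begin{equation}\label{dual}
\Big|\frac1P\sum_{x\in I}f^*_{\bq}(x)f^*_{\bq'}(x)\Big|^{4^{s-1}}\ll[f]_{d,\mathbf r,\mathbf r'}+P^{-1/2}.
\end{equation}
When $s=1$, the summand has period $q_1q_1'\le P^{1/2}$. By the Chinese remainder theorem its mean value is $dP^{-2}\sum_{a\equiv b\,(d)}f(a)f(b)=[f]_d$, and \eqref{dual} follows.

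When $s>1$, let $\tilde\bq$ and $\tilde\bq'$ be the tuples with the last entry deleted. For $x\in I$ we have $f^*_{\bq}(x)=\Av^{\tilde\bq}_{\bh}\Pi_{\bh}(x)b_{\bh}(x)$, where
\[
\Pi_{\bh}(x)=\prod_{\omega\in\{0,1\}^{s-1}\setminus\{0\}}f(x+\omega\cdot\bh),\qquad
b_{\bh}(x)=\frac{q_s}P\sum_{q_s\mid j}\partial_{\bh}f(x+j).
\]
The function $b_{\bh}$ is bounded and has period $q_s$. We expand $f^*_{\bq'}$ in the same way. H\"older's inequality and Lemma \ref{box}, with the subgroups $q_s\Z$ and $q_s'\Z$, give
\begin{align*}
\Big|\frac1P\sum_{x\in I}f^*_{\bq}(x)f^*_{\bq'}(x)\Big|^4
&\ll\Av^{\tilde\bq}_{\bh}\Av^{\tilde\bq'}_{\bh'}[1_I\Pi_{\bh}\Pi_{\bh'}]_{q_s,q_s'}\\
&=\Av^{q_s,q_s'}_{\mathbf j}\frac1P\sum_x\partial_{\mathbf j}1_I(x)\,(\partial_{\mathbf j}f)^*_{\tilde\bq}(x)\,(\partial_{\mathbf j}f)^*_{\tilde\bq'}(x).
\end{align*}
Here $\partial_{\mathbf j}1_I$ is the indicator function of a subinterval of $I$. Hence \eqref{dual} follows by H\"older's inequality, induction and \eqref{nest}.

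By Cauchy's inequality,
\[
(\E[f]_{\bq})^2\ll\E\,\frac1P\sum_{|x|\le P}f^*_{\bq}(x)f^*_{\bq'}(x),
\]
and also $[f_1]_d\ll d[f_1]_{(2)}^{1/2}$ for all $f_1\in\mathcal F$. Combining these bounds with \eqref{dual} and \eqref{nest}, we find that for any $Z\ge1$,
\begin{equation}\label{step}
(\E[f]_{\bq})^{2\cdot4^{s-1}}\ll P^{-1/2}+\Prob(d>Z)+Z\big(\E[f]_{1,1,\mathbf r,\mathbf r'}\big)^{1/2}.
\end{equation}
We now prove the lemma by induction on $s$, with $t(1)=2$ and $t(s)=2t(s-1)+2$. For every $A_1$ there is a $B_1$ with
\[
\E[f]_{1,1,\mathbf r,\mathbf r'}\ll L^{-A_1}+L^{B_1}[f]_{(t(s))}.
\]
This is trivial for $s=1$. For $s>1$ it follows from \eqref{nest} on applying the induction hypothesis first to $\mathbf r$, with $\mathbf r'$ fixed, and then to $\mathbf r'$. In \eqref{step} we take $Z$ to be a large power of $L$, and then we take $A_1$ large. The inequality $x^{1/C}\le Y^{-1}+Y^Cx$, valid for $x\ge0$ and $C,Y\ge1$, converts the result into the stated form.
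\end{proof}

\section{Sums of two squares of primes}\label{sec.two}

In this section we prove Proposition \ref{propA}. Throughout, $r$ is a fixed positive integer.

\subsection{Random Gaussian primes}

Let $\varpi_1,\dots,\varpi_k$ be independent random Gaussian primes, each taking the value $\zeta$ with probability $(8\sigma|\zeta|^2)^{-1}$ when $|\zeta|^2\in\mathcal P$. Put $D=|\varpi_1\cdots\varpi_k|^2$. Then
\begin{equation}\label{law}
\Prob(D=D_0)=(\Theta D_0)^{-1}\qquad(D_0\in\cD_0),
\end{equation}
and $\Prob(D\notin\cD_0)\le k^2/y_0$ is negligible. For $J\subseteq\{1,\dots,k\}$, let
\[
\gamma_J=\prod_{j\in J}\varpi_j\prod_{j\notin J}\overline\varpi_j.
\]
If $D\in\cD_0$, the $\gamma_J$ are primitive, and up to units they are the $2^k$ Gaussian integers of norm $D$. We write $\langle\,\cdot\,\rangle$ for the average over $\gamma=\gamma_J$.

Suppose that $D\in\cD_0$. The linear forms $\re(\gamma_Ju)$ and $\im(\gamma_Ju)$ in $u\in\Z[i]\cong\Z^2$ have coprime coefficients. For $J\ne J'$ we have $\gamma_J\overline\gamma_{J'}=d\beta^2$, where $d|\beta|^2=D$ and $\beta$ is a nonempty product of factors $\varpi_j$ or $\overline\varpi_j$ with distinct indices. Up to sign, the determinant of any two of the four forms attached to $J$ and $J'$ is one of
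\begin{equation}\label{dets}
D,\qquad d|\re\beta^2|,\qquad d|\im\beta^2|.
\end{equation}
These numbers lie in $[1,D]$, because $\beta$ is primitive and has odd norm greater than $1$.

\begin{lemma}\label{detlemma}
Fix $J\ne J'$, and let $\Delta$ be one of the three random variables \eqref{dets}, with $\Delta=1$ when $D\notin\cD_0$. Let $\Delta'$ be an independent copy, and let $Z=L^B$ with $B\ge1$ fixed. Then
\[
\Prob(\Delta<D/Z)\ll L/Z,\qquad\Prob\big((\Delta,\Delta')>2Z^4\big)\ll L^2/Z.
\]
\end{lemma}

\begin{proof}
We may restrict attention to the event that $D$ and its copy $D'$ lie in $\cD_0$. If a set contains $O(R^2/q+R)$ Gaussian integers of modulus at most $R$ for every $R\ge1$, then by dyadic summation $\varpi_j$ lies in it with probability
\begin{equation}\label{thin}
\ll L/q+y_0^{-1/2}.
\end{equation}
This applies to sectors of angle $O(1/q)$ and to sublattices of index $q$. Choose an index $j$ that occurs in $\beta$, and fix the other $\varpi_i$. The inequality $\Delta<D/Z$ confines $\varpi_j$ to $O(1)$ sectors of angle $O(1/Z)$. This proves the first bound.

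The probability that $(D,\Delta')>1$ or $(D',\Delta)>1$ is $O(kL/y_0)$. This settles the case $\Delta=D$, and in the other cases it allows us to ignore the factor $d$. Each of $|\re\beta^2|$ and $\frac12|\im\beta^2|$ is a product of two numbers of the form $\xi=|\re(\alpha\beta)|$ with $\alpha\in\{1,i,1\pm i\}$. So it suffices to show that $\Prob((\xi,\xi')>Z)\ll L^2/Z$ for two independent numbers of this kind. Up to sign, $\xi$ is a linear form in $\varpi_j$ with coprime coefficients, so $\Prob(q\mid\xi)$ satisfies \eqref{thin}. An integer greater than $Z$ has either a divisor in $(Z,Z^2]$ or a prime factor greater than $Z$, and $\xi'$ has at most $L$ prime factors. Therefore
\[
\Prob\big((\xi,\xi')>Z\big)\ll\sum_{Z<q\le Z^2}\frac{L^2}{q^2}+L\cdot\frac LZ\ll\frac{L^2}Z.\qedhere
\]
\end{proof}

\subsection{From primes to sifted integers}

For $D\in\cD_0$ and $u\in\Z[i]$, define
\[
Y(u)=\big\langle\lambda(\re\gamma u)\lambda(\im\gamma u)\big\rangle,\qquad
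Y^\sharp(u)=\big\langle\lambda^\sharp(\re\gamma u)\lambda^\sharp(\im\gamma u)\big\rangle.
\]
These functions depend only on $D$, and not on the choice of the $\varpi_j$.

\begin{lemma}\label{moment}
With probability $1-O(L^{-1})$, we have $D\in\cD_0$ and
\begin{equation}\label{mom1}
\frac Dn\sum_{u\in\Z[i]}\big(Y(u)-Y^\sharp(u)\big)^{2r}\le L^{2-\eps r}.
\end{equation}
\end{lemma}

\begin{proof}
All expectations in this proof are restricted to the event $D\in\cD_0$. By Markov's inequality, it suffices to show that the left side of \eqref{mom1} has expectation $O(L^{1-\eps r})$. That left side is the average over $J_1,\dots,J_{2r}$ of
\[
\Sigma=\frac Dn\sum_u\prod_{i=1}^{2r}F(\gamma_{J_i}u),\qquad
F(\zeta)=\lambda(\re\zeta)\lambda(\im\zeta)-\lambda^\sharp(\re\zeta)\lambda^\sharp(\im\zeta).
\]
The sum is supported on the disc $\Omega=\{u\in\Z[i]:|u|\le2PD^{-1/2}\}$.

\medskip
{\sl Case 1: every set among the $J_i$ occurs at least twice.} Suppose that there are $j\le r$ distinct sets. Such tuples form a proportion $O(2^{-k(2r-j)})$ of all tuples. Let $\psi(\zeta)$ be $1$ if $|\re\zeta|$ and $|\im\zeta|$ are both prime, and $0$ otherwise. For $\mu\ge2$,
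\[
|F(\zeta)|^\mu\ll L^{2\mu}\psi(\zeta)+L^{\mu/5}\le L^{2\mu-2}\big(1+L^2\psi(\zeta)\big).
\]
For any $j'\le j$ of the distinct sets, the number of $u\in\Omega$ at which all the corresponding $\psi(\gamma_Ju)$ equal $1$ is $O\big(nD^{-1}(\ell/L)^{2j'}\big)$. To see this, apply Lemma \ref{sieve}(a) with $Q=z=n^{1/100}$, sifting by the primes $p>4r$ that divide no determinant of two of the $2j'$ forms. Then $h(p)=2j'/p+O(p^{-2})$ and $r_d\ll dP$, and the product of the determinants is at most $n$. The $O(zP)$ points at which some form is less than $z$ in modulus are counted trivially.

It follows that $\Sigma\ll\ell^{2r}L^{2(2r-j)}$. Since $2^k\ge L^{2+\eps}$ and $2r-j\ge r$, this case contributes $O(\ell^{2r}L^{-\eps r})$.

\medskip
{\sl Case 2: some set, say $J_1$, occurs only once.} We show that $\E|\Sigma|$ is negligible, uniformly in the $J_i$. We have
\[
F(\zeta)=Lg(\re\zeta)\lambda(\im\zeta)+L\lambda^\sharp(\re\zeta)g(\im\zeta).
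\]
So, up to a factor $O(L^{4r})$, it suffices to consider
\[
\Sigma_1=\frac D{P^2}\sum_uf(u)b_1(u)\cdots b_s(u),\qquad f(u)=g(\re\gamma u)1_{|\im\gamma u|\le P}.
\]
Here $\gamma$ is $\gamma_{J_1}$ or $-i\gamma_{J_1}$, $s=4r-1$, $b_1$ is a bounded function of $\im\gamma u$, and every other $b_i$ is a bounded function of one of the forms attached to $J_2,\dots,J_{2r}$.

Let $H_i\subset\Z[i]$ be the kernel of the form on which $b_i$ depends. It is generated by a vector of length $D^{1/2}$, and $u\mapsto\re\gamma u$ maps it bijectively onto $q_i\Z$, where $q_i$ is one of the numbers \eqref{dets} and $q_1=D$. We apply Lemma \ref{box} with $M=P^2/D$ and $M_i=P/D$.

Fix $h_2,\dots,h_s$, and let $g_1$ be the result of applying to $g$ the operators $\partial_{\re\gamma h_i}$ for $2\le i\le s$. On the coset of $H_1$ given by $\im\gamma u=y$, the value of $\re\gamma u$ runs over a class $ay\pmod D$, where $a$ is a fixed unit modulo $D$. Hence
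\[
\sum_{h_1\in H_1}\sum_u\partial_{\bh}f(u)\le\sum_{|y|\le P}\Big(\sum_{x\equiv ay\,(D)}g_1(x)\Big)^2\ll\frac PD\sum_{D\mid h}\sum_x\partial_hg_1(x).
\]
We conclude that
\[
|\Sigma_1|^{2^s}\ll\frac{D^s}{q_1\cdots q_s}[g]_{\bq}.
\]
Also $\Sigma_1\ll1$ trivially. By Lemma \ref{detlemma}, for every fixed $B$,
\[
\E|\Sigma_1|^{2^s}\ll L^{1-B}+L^{Bs}\,\E[g]_{\bq}.
\]
Lemma \ref{detlemma} also gives \eqref{spread}, so $\E[g]_{\bq}$ is negligible by Lemmas \ref{uniform} and \ref{concat}. Thus $\E|\Sigma_1|$ is negligible.
\end{proof}

\subsection{The sifted integers}

It remains to show that $Y^\sharp(u)$ is rarely small. Let $D\in\cD_0$, and write $T(\zeta)=\re\zeta\cdot\im\zeta$. The proportion $\theta_p$ of the nonzero classes $u\in\Z[i]/p\Z[i]$ with $p\nmid T(\gamma_Ju)$ does not depend on $J$. It equals $(p-1)/(p+1)$ when $p\nmid D$, and $p/(p+1)$ when $p\mid D$. Define
\[
U_x(u)=\Big\langle\prod_{p<x}\theta_p^{-1}1_{p\nmid T(\gamma u)}\Big\rangle,\qquad
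\rho_p=\max_{u\not\equiv0\,(p)}\big\langle1_{p\mid T(\gamma u)}\big\rangle.
\]
Again, these depend only on $D$. Since $\theta_p\ge(1-1/p)^2$, we have
\begin{equation}\label{YU}
Y^\sharp(u)\ge U_w(u)\qquad\text{when }D|u|^2\le n.
\end{equation}

\begin{lemma}\label{small}
There is an absolute constant $c\in(0,1/10)$ such that the following holds with $v=L^c$. With probability $1-O(L^{-c/3})$, we have $D\in\cD_0$ and
\begin{gather}
U_v(u)\ge\ell^{-5}\quad\text{for every primitive $u$ with }D|u|^2\in\cM,\label{Uv}\\
\rho_p\le L^{-c/6}\quad\text{for }v\le p\le L^{r+7}.\label{rho}
\end{gather}
\end{lemma}

\begin{proof}
For odd squarefree $q\le L^{r+7}$, let $G_q$ be the group of elements of norm $1$ in $\Z[i]/q\Z[i]$. It is the product of the cyclic groups $G_p$, $p\mid q$, which have order $p-(\frac{-1}p)$. The homomorphism $\zeta\mapsto\zeta/\overline\zeta$ maps the units modulo $q$ onto $G_q$. Since $q$ is bounded by a power of $\log y_0$, the Siegel--Walfisz theorem for $\Z[i]$ (see \cite{Mit}) and partial summation show that $\xi_j=\varpi_j/\overline\varpi_j$ takes each value in $G_q$ with probability $|G_q|^{-1}$, up to a negligible error.

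Put $\xi_J=\prod_{j\in J}\xi_j$, so that $\gamma_Ju\equiv\xi_J\zeta\pmod q$ with $\zeta=\gamma_\emptyset u$. For odd $p\le L^{r+7}$ and $u\not\equiv0\pmod p$,
\begin{equation}\label{fourth}
\text{all $\xi\in G_p$ with $p\mid T(\xi\zeta)$ have the same fourth power.}
\end{equation}
Indeed, if $p$ divides $|\zeta|^2$, then $\xi\zeta$ is a nonzero class of norm $0$, and no such $\xi$ exists. Otherwise the condition reads $\xi^4=(\overline\zeta/\zeta)^2$.

We first prove \eqref{Uv}. For a nontrivial character $\chi$ of $G_q$, independence gives
\[
\E|\langle\chi(\xi_J)\rangle|^2=\prod_{j\le k}\E\,\frac{1+\re\chi(\xi_j)}2\ll2^{-k}\le L^{-2}.
\]
Hence, with probability $1-O(L^{-3/10})$,
\begin{equation}\label{chars}
\sum_{q\le L^{1/10}}\ \sum_{\chi\ne1}|\langle\chi(\xi_J)\rangle|\le L^{-1/2},
\end{equation}
where $q$ is odd and squarefree. Assume this, and let $u$ be as in \eqref{Uv}. The congruences defining $\cM$ show that $(T(\gamma_Ju),30)=1$ for all $J$. We sift the $2^k$ sets $J$ by the conditions $p\mid T(\gamma_Ju)$ for $7\le p<v$. Let $h(p)$ be the proportion of $\xi\in G_p$ with $p\mid T(\xi\zeta)$. By \eqref{fourth}, $h(p)\le4/|G_p|\le1/2$. By Fourier expansion on $G_q$ and \eqref{chars}, the remainders up to $Q=L^{1/10}$ total at most $2^kL^{-1/2}$. If $c$ is small enough, Lemma \ref{sieve}(a) with $\kappa=4$ shows that a proportion $\gg\ell^{-4}$ of the sets survive. This gives \eqref{Uv}.

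For \eqref{rho}, take two disjoint blocks of $j_0=\lfloor c\ell/4\rfloor$ indices, and note that $3^{j_0}\le v^{1/3}$. Suppose that the elements $\xi_J^4\in G_p$ are distinct as $J$ runs over the subsets of one block. Fixing the part of $J$ outside that block and using \eqref{fourth}, we get $\rho_p\le2^{-j_0}\le L^{-c/6}$. A block fails to have this property only if a nontrivial product of its $\xi_j^4$, with exponents in $\{0,\pm1\}$, equals $1$. This has probability $O(3^{j_0}/p)=O(p^{-2/3})$. So both blocks fail with probability $O(p^{-4/3})$, and the sum over $p\ge v$ is $O(L^{-c/3})$.
\end{proof}

To pass from $v$ to $w$ we regard the sifting as a martingale, as in the random sieve of Banks, Ford and Tao \cite{BFT}.

\begin{lemma}\label{middle}
If $D\in\cD_0$ satisfies \eqref{rho}, then
\[
\frac Dn\sum_{\substack{D|u|^2\le n\\u\ \mathrm{primitive}}}\big(U_w(u)-U_v(u)\big)^{2r}\ll L^{-cr/7}.
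\]
\end{lemma}

\begin{proof}
Extend the sum to all $u$ in the disc that are divisible by no rational prime $p<w$, and expand the power. We obtain a linear combination, with coefficients of total size $L^{O(1)}$, of the numbers of $u$ in the disc that avoid a given set of $O(p)$ classes modulo each $p<w$. By Lemma \ref{sieve}(a) with $Q=n^{1/100}$, each such number is the area of the disc times the product of the local densities, up to a negligible multiple of $n/D$. (If some local density vanishes, both sides are zero.) So it suffices to bound $\E(U_w-U_v)^{2r}$ when $D$ is fixed and the classes $u\bmod p$, for $p<w$, are independent and uniformly distributed over the nonzero classes.

In this model $U_x$ is a martingale. Since $\prod_{p'<p}\theta_{p'}^{-1}\ll(\log p)^2$, its increment at $p$ is
\[
\ll(\log p)^2\big(\langle1_{p\mid T(\gamma u)}\rangle+1/p\big).
\]
The bracket has mean $O(1/p)$, and it is always $O(\rho_p)$ because $\rho_p\ge1-\theta_p\gg1/p$. Rosenthal's inequality \cite[Theorem 2.12]{HH} bounds the $2r$th moment of a sum of martingale increments, up to a constant, by the $r$th moment of the sum of their conditional variances plus the sum of their $2r$th moments. Thus
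\begin{equation}\label{ros}
\E(U_w-U_v)^{2r}\ll\Big(\sum_{v\le p<w}\frac{(\log p)^4\rho_p}p\Big)^r+\sum_{v\le p<w}\frac{(\log p)^{4r}\rho_p^{2r-1}}p.
\end{equation}

By \eqref{rho}, the primes $p\le L^{r+7}$ contribute $O(L^{-cr/7})$. If $p$ divides none of the determinants \eqref{dets} for any pair $J\ne J'$, then for each $u\not\equiv0\pmod p$ at most one $J$ has $p\mid T(\gamma_Ju)$. For such primes $\rho_p\le L^{-2}$, and as $\log w\le L^{1/10}$ they contribute $O(L^{-r})$. There remain at most $3\cdot4^kL\le L^6$ primes, each greater than $L^{r+7}$. For these we use $\rho_p\le1$, and they contribute $O(L^{-r/2})$ to \eqref{ros}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
Let $\cD$ be the set of $D\in\cD_0$ that satisfy \eqref{mom1}, \eqref{Uv} and \eqref{rho}. By \eqref{law} and Lemmas \ref{moment} and \ref{small}, \eqref{Dgood} holds with $c_0=c/3$.

Suppose that $m\in\cM$ is divisible by $D\in\cD$ and is not a sum of two squares of primes. Since $m/D$ is twice a product of primes $p\equiv1\pmod4$, we can write $m=D|u|^2$ with $u$ primitive. Then $Y(u)=0$. By \eqref{YU} and \eqref{Uv},
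\[
|Y(u)-Y^\sharp(u)|+|U_w(u)-U_v(u)|\ge\ell^{-5}.
\]
By \eqref{mom1} and Lemma \ref{middle}, the number of such $m$ is
\[
\ll\sum_{D\in\cD}\frac nD\,\ell^{10r}\big(L^{2-\eps r}+L^{-cr/7}\big).
\]
This is $O(nL^{-A})$ once $r$ is large enough in terms of $A$ and $\eps$.
\end{proof}

\section{Sieve construction}\label{sec.sieve}

In this section we prove Proposition \ref{propB}. The scheme is that of \cite{Gre} and \cite[\S5]{Sun}, except that we sift separately for each $a$ and average over $D$. We assume that $\eps<c_0$, and we put $z=n^{1/2-4\eta}$.

\subsection{Local densities}

For squarefree $q$ coprime to $30$, let $h_a(q)$ be the proportion of the reduced classes $x\bmod q$ with $x^2\equiv n-a^2\pmod q$. Then $h_a$ is multiplicative, $h_a(p)\le2/(p-1)$, and
\[
h_a(p)=\frac1{p-1}\Big(1+\Big(\frac{n-a^2}p\Big)\Big)\qquad(p\nmid n-a^2).
\]
For odd $q$, let $\nu(q)$ count the pairs of reduced classes $a,x$ with $a^2+x^2\equiv n\pmod q$. This function is multiplicative, with $\nu(p^j)=p^{j-1}\nu(p)$ and $\nu(p)\le2p$. Moreover, $\nu(p)=p+O(1)$ when $p\nmid n$.

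For an odd prime $p\nmid n$, the sum of $(\frac{n-a^2}p)$ over $a\bmod p$ is $\pm1$, and by Weil's bound its twists by additive characters are $O(p^{1/2})$. Completing the sum, we obtain for distinct such primes
\[
\sum_{a\le P}\Big(\frac{n-a^2}{pp'}\Big)\ll\frac P{pp'}+(pp')^{1/2}L,
\]
where $a$ runs over all positive integers. Divide the primes $p\nmid n$ in $[y_0,z)$ into $O(L)$ sets $\mathcal B$ according to their dyadic interval and their class modulo $4$. For each set,
\[
\frac1P\sum_{a\le P}\Big|\sum_{p\in\mathcal B}\frac1p\Big(\frac{n-a^2}p\Big)\Big|^2\ll\frac1{y_0}+\frac{zL}P,
\]
which is negligible. So for all but a negligible proportion of $a\le P$, every inner sum is $O(L^{-2})$. For these $a$, if $a<P$, Mertens' theorem gives
\begin{equation}\label{regular}
\sum_{\substack{w_1\le p<w_2\\p\equiv j\,(4)}}h_a(p)=\frac12\log\frac{\log w_2}{\log w_1}+O\Big(\frac1{\log w_1}\Big)\qquad(j=1,3;\ y_0\le w_1<w_2\le z).
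\end{equation}
We delete from $\cQ$ the primes that fail \eqref{regular} and those outside $[P/L,\,P(1-L^{-2\eps})]$. We still have $|\cQ|\gg PL^{-1-\eps}$.

For $a\in\cQ$, \eqref{regular} gives $\sum_{p\in\mathcal P}h_a(p)=\sigma+O(L^{-\eps})$. Each term is $O(1/y_0)$, so raising this to the $k$th power gives $\sum_{D\in\cD_0}h_a(D)=(1+o(1))\Theta$. On the other hand, for each $D\in\cD_0$ the Brun--Titchmarsh inequality gives
\[
\sum_{a\in\cQ}h_a(D)\ll\frac{P\nu(D)}{L\phi(D)^2}\ll\frac P{LD}.
\]
By \eqref{Dgood}, and since $\eps<c_0$, it follows that
\begin{equation}\label{mass}
\sum_{a\in\cQ}\sum_{D\in\cD}h_a(D)\gg P\Theta L^{-1-\eps}.
\end{equation}

\subsection{The lower bound}

Let $\mathcal J$ be the set of primes in $(\frac14PL^{-\eps},\frac12PL^{-\eps}]$, and put $X=|\mathcal J|/4\asymp PL^{-1-\eps}$. For $a\in\cQ$ we have $5\nmid n-a^2$, so there is an $x_a\in\{1,2\}$ with $n-a^2-x_a^2\equiv\pm2\pmod5$. We sift the set
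\[
\mathcal S(a)=\{n-a^2-x^2:x\in\mathcal J,\ x\equiv x_a\ (\mathrm{mod}\ 5)\}.
\]
Its elements are positive and satisfy the two congruences in the definition of $\cM$.

For squarefree $q\le n^{1/2-\eta}$ coprime to $30$, write $h_a(q)X+r_a(q)$ for the number of multiples of $q$ in $\mathcal S(a)$. Let $e(q,j)$ be the number of primes of $\mathcal J$ in the reduced class $j\bmod q$, minus $|\mathcal J|/\phi(q)$. Given $j$, there are $O(\tau(q)P/q)$ integers $a\le P$ with $a^2\equiv n-j^2\pmod q$. Hence
\begin{align}\label{BDH}
\sum_q\tau(q)\sum_{a\in\cQ}|r_a(q)|
&\ll P\sum_q\frac{\tau(q)^2}q\sum_j|e(5q,j)|\notag\\
&\ll P\Big(\sum_q\frac{\tau(q)^4}q\Big)^{1/2}\Big(\sum_q\sum_je(5q,j)^2\Big)^{1/2}\ll nL^{-A}
\end{align}
for every fixed $A$, by the Barban--Davenport--Halberstam theorem \cite[Chapter 29]{Dav}.

Let $W_D$ be the product of the primes $p\nmid D$ with $7\le p<y_1$. Let $S(a,D)$ count the $m\in\mathcal S(a)$ such that
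\begin{equation}\label{survive}
D\mid m,\qquad(m,W_D)=1,\qquad p\nmid m\ \text{ for all }p\equiv3\ (\mathrm{mod}\ 4)\text{ with }y_1\le p<z.
\end{equation}
Suppose that $d\le n^{1/2-3\eta}$ is a product of distinct primes of the last kind. By Lemma \ref{sieve}(a) with $Q=n^\eta$, the number of $m\in\mathcal S(a)$ with $Dd\mid m$ and $(m,W_D)=1$ is
\[
Xh_a(Dd)\prod_{p\mid W_D}(1-h_a(p))\big(1+O(\exp(-L^\eps))\big)+O\Big(\sum_{d'\mid W_D,\ d'\le n^\eta}|r_a(Ddd')|\Big).
\]
Each modulus $q=Ddd'$ arises in at most $\tau(q)$ ways. So by \eqref{BDH}, the errors summed over $a$, $D$ and $d$ are a negligible multiple of $n$.

We now impose the last condition in \eqref{survive} by Lemma \ref{sieve}(b) with $Q=n^{1/2-3\eta}$. Its hypothesis follows from \eqref{regular}, and $s-1\asymp\eta$. By \eqref{regular} again, the product of $1-h_a(p)$ over the primes of both stages is
\[
\gg\frac1{(\log y_0)^2}\cdot\frac{\log y_0}{\log y_1}\cdot\Big(\frac{\log y_1}L\Big)^{1/2}=L^{-1+2\eps}.
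\]
Using \eqref{mass}, we arrive at
\begin{equation}\label{lower}
\sum_{a\in\cQ}\sum_{D\in\cD}S(a,D)\gg\eta^{1/2}L^{-1+2\eps}X\cdot P\Theta L^{-1-\eps}\gg n\Theta L^{-3-5\eps/2}.
\end{equation}
No pair $a,x$ is counted twice here, since $D$ is the product of the primes in $[7,y_1)$ that divide $m$.

\subsection{Switching}

Suppose that $m=n-a^2-x^2$ is counted in \eqref{lower} but $m\notin\cM$. As $m/2\equiv1\pmod4$, the number of its prime factors $p\equiv3\pmod4$, counted with multiplicity, is even. All of them are at least $z$. Hence
\[
m=2Dbqq',\qquad z\le q\le q',\qquad q\le P,\qquad b\le n^{8\eta},
\]
where $q\equiv q'\equiv3\pmod4$ are primes. Every prime factor of $b$ is congruent to $1$ modulo $4$, and either divides $D$ or is at least $y_1$. If $q\mid n$, then $a=x=q$, which accounts for $O(1)$ pairs. So we assume that $q\nmid n$.

Fix $D$, $b$ and $q$, and consider all pairs of integers $a,x\in[1,P]$ with $(ax,Db)=1$ and $Dbq\mid n-a^2-x^2$. The pairs that concern us survive when we sift by the conditions
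\[
p\mid ax(n-a^2-x^2)\qquad(p<n^{1/100},\ p\nmid30Dbn).
\]
The conic $a^2+x^2\equiv n\pmod q$ has $q+1$ points. The sum of a nontrivial additive character over these points is, up to sign, a Kloosterman sum with one argument coprime to $q$, so it is at most $2q^{1/2}$ in modulus. By completion, for $t\le P$ coprime to $q$, the number of $a,x\in[1,P]$ on the conic and in a given pair of classes modulo $t$ is
\[
\frac{P^2}{t^2}\cdot\frac{q+1}{q^2}+O\big(Pq^{-1/2}L^2\big).
\]
Taking $t=Dbd$, we see that Lemma \ref{sieve}(a) applies with main term $P^2\nu(Db)(q+1)(Dbq)^{-2}$ and
\[
1-h(p)=\frac{(p-1)^2-\nu(p)}{p^2}=1-\frac3p+O\Big(\frac1{p^2}\Big),\qquad r_d\ll(Dbd)^2n^{1/4+o(1)}.
\]
With $Q=n^{1/100}$, the number of surviving pairs is therefore
\[
\ll\frac{n\ell^3}{L^3}\cdot\frac{\nu(Db)}{(Db)^2q}+n^{0.28+o(1)}.
\]

It remains to sum over $q$, $b$ and $D$. We have $\sum_{z\le q\le P}1/q\ll\eta$ and
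\[
\sum_b\frac{\nu(Db)}{(Db)^2}\le\prod_{p\mid D}\frac{\nu(p)}{p(p-1)}\prod_{\substack{y_1\le p\le n^{8\eta}\\p\equiv1\,(4)}}\Big(1+\frac{\nu(p)}{p(p-1)}\Big)\ll\frac1D\Big(\frac{\eta L}{\log y_1}\Big)^{1/2}=\frac{L^{\eps/2}}D.
\]
So the pairs with $m\notin\cM$ contribute
\[
\ll n\Theta\ell^3L^{-3-9\eps/2}+n^{4/5}
\]
to the left side of \eqref{lower}. This is of smaller order than the right side, and Proposition \ref{propB} follows. \qed

\section{The proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec.proof}

Apply Proposition \ref{propA} with $A=20$. Let $\cD$ be the set it provides, and let $\mathcal E$ be the set of exceptional $m$. An integer $j\ge1$ has at most $\tau(j)$ representations as a sum of two positive squares. So the number of pairs of primes $a,x$ with $n-a^2-x^2\in\mathcal E$ is at most
\[
|\mathcal E|^{1/2}\Big(\sum_{j\le n}\tau(j)^2\Big)^{1/2}\ll nL^{-8}.
\]

Now let $\cQ$ be any set as in Proposition \ref{propB}. By \eqref{Theta}, and since $\eps$ is small, the pairs just counted are a vanishing proportion of those provided by that proposition. For each of the others, $n-a^2-x^2$ is a sum of two squares of primes. Hence the number of solutions of \eqref{eq} with $p_4\in\cQ$ is
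\begin{equation}\label{final}
\gg n\Theta L^{-3-3\eps}=nL^{-5-2\delta+O(\eps)}.
\end{equation}

Taking $\cQ$ to be the set of all primes $a\le P$ with $a^2\not\equiv n\pmod5$, we obtain Theorem \ref{thm1}, since $\eps$ can be arbitrarily small. For Theorem \ref{thm2}, fix one admissible value of $\eps$. If there were at least $PL^{-1-\eps}$ primes of the kind described in that theorem, we could take them as $\cQ$. Then \eqref{eq} would have no solution with $p_4\in\cQ$, contrary to \eqref{final}. This proves Theorem \ref{thm2} with $c=\eps$. \qed

\end{document}
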